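# Commuting Differential Operators and Polynomial Integrals for Smooth Real Periodic Potentials

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [1] A. E. Mironov studied whether commuting differential operators in two variables can have coefficients that are at once smooth, real and periodic. His model was the theorem of Feldman, Knörrer and Trubowitz [2]: a two-dimensional Schrödinger operator with a real periodic potential is finite-gap at all energies only if its variables separate.

We solve the underlying problem for Schrödinger operators in every dimension, with no finite-gap assumption and no bound on the order. We find all smooth real periodic $V$ for which $H=-\Delta+V$ commutes with a nontrivial periodic differential operator. The same proof solves the corresponding problem of classical mechanics.

Let $V=\sum_{a\in\Lambda^*}\hat V_ae^{ia\cdot x}$ be a real $C^\infty$ function on a flat torus $\mathbb R^n/\Lambda$. Its *spectrum* is $S(V)=\{a\ne0:\hat V_a\neq0\}$. We call $V$ *indecomposable* if $S(V)$ spans $\mathbb R^n$ and does not split into two nonempty mutually orthogonal parts. In general there is an orthogonal decomposition
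$$\mathbb R^n=E_0\oplus E_1\oplus\dots\oplus E_r,\qquad V=\mathrm{const}+V^{(1)}+\dots+V^{(r)},$$
where $V^{(j)}$ is an indecomposable potential on $E_j$. Let $H_j$ be the Hamiltonian on $E_j$ with potential $V^{(j)}$.

An *integral* of $H$ is a differential operator with smooth $\Lambda$-periodic coefficients that commutes with $H$. For $\rho>0$ put
$$f_\rho(\zeta)=-\sum_{k\ge1}\frac{k\cos k\zeta}{\sinh k\rho}.$$
Up to an additive constant this is $\wp(\zeta+i\rho)$, where $\wp$ has periods $2\pi$ and $2i\rho$. For $0<\phi<\pi/4$ put
$$\begin{aligned}V_{\phi,\rho}={}&2f_\rho(x_1\cos\phi+x_2\sin\phi)+2f_\rho(x_1\cos\phi-x_2\sin\phi)\\&+(\tan^2\phi-1)f_{2\rho}(2x_1\cos\phi)+(\cot^2\phi-1)f_{2\rho}(2x_2\sin\phi).\end{aligned}$$
This potential is real analytic, doubly periodic and indecomposable. Two potentials are *equivalent* if they differ by a Euclidean motion, a dilation $V(x)\mapsto c^2V(cx)$ and an additive constant.

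**Theorem 1.** *Let $n\ge2$ and let $V$ be indecomposable. The operator $H=-\Delta+V$ has an integral that is not a polynomial in $H$ if and only if $n=2$ and $V$ is equivalent to some $V_{\phi,\rho}$. In that case there is such an integral of order four.*

Thus a smooth real periodic nonseparable integrable operator does exist in dimension two, and no indecomposable one exists in higher dimensions. Over $\mathbb C$ these operators belong to the deformed $BC_2$ family of Chalykh, Etingof and Oblomkov [3, Section 4.3], with non-integer multiplicities allowed. Four of its eight one-particle couplings are set to zero, in such a way that a shifted real plane misses all the poles. We have not found this real form in the literature. The main content of the theorem is that there is nothing else.

**Theorem 2.** *Every first integral of the classical Hamiltonian $H=|p|^2+V$ on $T^*(\mathbb R^n/\Lambda)$ that is polynomial in the momenta, with smooth coefficients, is a polynomial in $H_1,\dots,H_r$ and the momenta along $E_0$.*

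For $n=2$ this proves the conjecture, associated with Kozlov (see [4]), that a natural system on a flat torus with an additional polynomial integral has one of degree at most two. Trigonometric polynomial potentials were treated by Kozlov and Treshchev [5] and by Combot [6]. Integrals of degrees three to five were studied in [7]–[10].

Following Chalykh and Veselov [11], call $-\Delta+V$ *algebraically integrable* if it lies in a commutative ring of integrals whose principal symbols separate generic points of $\mathbb C^n$. For $n=1$ this means that there is an integral of odd order, that is, that $V$ is finite-gap [12].

**Theorem 3.** *The ring of integrals of $-\Delta+V$ is generated by the derivatives along $E_0$ and the integrals of $H_1,\dots,H_r$. The operator is algebraically integrable if and only if $V$ is a sum of one-dimensional finite-gap potentials in mutually orthogonal directions.*

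This is a counterpart of [2] in all dimensions. The hypothesis in [2] is stated in terms of the Bloch variety.

Several ingredients are known. Relation (5) below is the second-order condition of perturbation theory, and the end of the proof of Lemma 5 adapts the vertex argument of [5]. Equation (8) and Lemma 8 are the first locus conditions of [13, 14]. For potentials with given inverse-square singularities, Taniguchi [15, 16] derived conditions of this kind, and the symmetry of the principal symbol, from the existence of a commuting operator. Here no singularities are assumed. We show that a smooth potential with an integral must have complex poles, and then use reality to locate them.

Section 2 studies these poles for $n=2$. Section 3 proves Theorem 1 for $n=2$. Section 4 completes the proofs of all three theorems.

## 2. Complex Singularities of the Potential

We treat the quantum case ($\hbar=1$) and the classical case ($\hbar=0$) together. Lemmas 1 and 2 continue the potential and the integral meromorphically to $\mathbb C^2$. Lemmas 3 and 4 show that a line of poles is either of Lamé type or an axis of symmetry. Lemma 5 shows that poles exist. This settles the classical problem for indecomposable $V$ and $n=2$.

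Assume that $V$ has mean zero, and identify operators with their Weyl symbols. A polynomial $F(x,p)$ in $p$ is an integral exactly when
$$2p\cdot\partial_xF=\sum_{k\ge0}\frac{(-\hbar^2/4)^k}{(2k+1)!}\,\partial_x^{2k+1}V\cdot\partial_p^{2k+1}F,\tag{1}$$
where the dot contracts all indices. The even and odd parts of $F$ in $p$ are integrals separately. So we may write $F=F_N+F_{N-2}+\cdots$, with $F_k$ homogeneous of degree $k$.

Put $\partial_a=a\cdot\partial_p$ and expand (1) in a Fourier series. The top degree shows that $F_N=P(p)$ is independent of $x$. The next shows that $Q_a=\partial_aP/(a\cdot p)$ is a polynomial for $a\in S(V)$, and that
$$F_{N-2}=\tfrac12\sum_a\hat V_aQ_a(p)e^{ia\cdot x}+C(p).\tag{2}$$
The next gives
$$2(m\cdot p)\hat F_{N-4,m}=\tfrac12\sum_{a+b=m}\hat V_a\hat V_b\,\partial_aQ_b+\hat V_m\Bigl(\partial_mC+\frac{\hbar^2}{24}\partial_m^3P\Bigr).\tag{3}$$
If $P=c|p|^N$, we can lower the degree by subtracting $cH^{N/2}$. Hence, if not all integrals are polynomials in $H$, there is one whose $P$ is not $O(n)$-invariant.

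**For the rest of this section $n=2$, $V$ is indecomposable, and $F$ is such an integral.** Thus $P_\theta=p_1\partial_{p_2}P-p_2\partial_{p_1}P$ is a nonzero polynomial. Write $m^\perp=(-m_2,m_1)$ and $a\wedge b=a^\perp\cdot b$. Two directions are *oblique* if they are neither parallel nor orthogonal. By indecomposability, every direction is oblique to some vector of $S(V)$.

Call the line through $m\in\Lambda^*\setminus0$ *critical* if $P_\theta(m^\perp)=0$, or equivalently $\partial_mP(m^\perp)=0$. There are at most $N$ critical lines, and they contain $S(V)$. Choose unit vectors $\alpha_j$ on them. Then
$$V=\sum_jv_j(\alpha_j\cdot x),\qquad v_j=w_j',$$
with real periodic $w_j$. We call $\alpha_j$ *active* if $v_j\ne0$.

For nonparallel $a,b$ with $a+b=m$, differentiation gives
$$\partial_aQ_b+\partial_bQ_a=-\frac{a\cdot b}{(a\wedge b)^2}\,\partial_mP\qquad\text{at }p=m^\perp.\tag{4}$$
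So (3) implies
$$\sum_{a+b=m}\frac{a\cdot b}{(a\wedge b)^2}\hat V_a\hat V_b=0\qquad\text{for }m\text{ off the critical lines}.\tag{5}$$
Equivalently, $\sum_{k<l}c_{kl}w_kw_l=\sum_ku_k$ for some periodic functions $u_k(\alpha_k\cdot x)$, where $c_{kl}=\alpha_k\cdot\alpha_l/(\alpha_k\wedge\alpha_l)^2$.

Whenever an index $j$ is fixed, we use the coordinates $s=\alpha_j\cdot x$, $t=\alpha_j^\perp\cdot x$, and put
$$U=V-v_j,\qquad W=\sum_{k\ne j}c_{jk}w_k,\qquad G=\sum_{k\neq j}u_k,\qquad Z=\sum_{k<l;\ k,l\ne j}c_{kl}w_kw_l.$$
Then
$$w_jW=u_j+G-Z.\tag{6}$$
All these functions are periodic in $t$. The coefficients of $e^{i\beta t}$ with $\beta\neq0$ satisfy
$$W_\beta(s)w_j(s)=G_\beta(s)-Z_\beta(s).\tag{7}$$
Each direction contributes at most one exponential to $W_\beta$ and to $G_\beta$, and different directions contribute different exponentials. By indecomposability, $W_\beta\ne0$ for some $\beta\ne0$.

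**Lemma 1.** *The functions $w_j$ and $u_j$ extend meromorphically to $\mathbb C$. If $z$ is a pole of $w_j$, then*
$$\partial_sU=0\quad\text{on the line }s=z.\tag{8}$$

*Proof.* For $f=\sum f_\xi e^{i\xi s}$ put
$$\|f\|_r=\sum(1+|\xi|)^re^{\epsilon\min(|\xi|,M)}|f_\xi|.$$
These norms are submultiplicative and finite on smooth periodic functions. The constants below are independent of $M$ and of small $\epsilon\geq0$.

For each $j$ fix $\beta\ne0$ with $W_\beta\ne0$. A term of $Z_\beta$ comes from frequencies $a,b$ on critical lines other than $\mathbb R\alpha_j$, with $(a+b)\cdot\alpha_j^\perp=\beta$. Hence $1+|a|$ and $1+|b|$ are comparable, and
$$\|Z_\beta\|_{2r}\le C\max_k\|w_k\|_r^2.$$

The function $W_\beta$ is a multiple of an exponential times a product of factors $e^{i\delta s}-\zeta$, where $\delta\alpha_j$ generates $\Lambda^*\cap\mathbb R\alpha_j$. Division by a factor with $|\zeta|\ne1$ is bounded in our norms. If $|\zeta|=1$ and $f$ is smooth, we recover the coefficients of $f$ from those of $(e^{i\delta s}-\zeta)f$ by summing from $\pm\infty$. This gives $\|f\|_{r-1}\le C\|(e^{i\delta s}-\zeta)f\|_r$.

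So there is $d$ such that $\|w_j\|_{2r-d}\le C\|W_\beta w_j\|_{2r}$ for all $j$ and $2r\ge d$. Take $r=d+1$ and $X(\epsilon)=\max_j\|w_j\|_r$. By (7), $\|w_j\|_{r+1}\le C(1+X^2)$. Splitting the series at $|\xi|=R$ gives
$$X(\epsilon)\le e^{\epsilon R}X(0)+CR^{-1}(1+X(\epsilon)^2).$$
For large $R$ and $\epsilon R\le\log 2$ this excludes $X(\epsilon)=3X(0)$. By continuity $X(\epsilon)<3X(0)$. Letting $M\to\infty$, we see that all $w_j$, and hence all $u_j$, are holomorphic in a strip.

Put $q=\max_{j\neq k}|\alpha_j\cdot\alpha_k|<1$. Suppose that all $w_k,u_k$ are meromorphic for $|\mathrm{Im}\,\zeta|<\rho$. For generic real $t$, the functions $W,G,Z$ and their $t$-derivatives are meromorphic for $|\mathrm{Im}\,s|<\rho/q$. So is $w_j=\partial_t(G-Z)/\partial_tW$, and so is $u_j$ by (6). Iteration proves the first assertion.

At a pole of $w_j$, the same formula shows that $\partial_tW=0$ on $s=z$. Since $\partial_t^2W=\partial_sU$, we obtain (8). ∎

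A *pole line* is a line $\alpha_j\cdot x=z$ in $\mathbb C^2$, where $z$ is a pole of $v_j$. These poles have no residue, so their order is at least two. The imaginary part of a pole line is its *wall*, a real line in the plane $y=\mathrm{Im}\,x$. The walls form a locally finite family that misses the origin. Since $V$ is real, the family is symmetric under $y\mapsto-y$. The walls cut the plane into *cells*.

Let $\omega\in\mathbb R^2$ be Diophantine with respect to $\Lambda^*$, with $P_\theta(\omega)\neq0$. The equation
$$\hbar\Delta\sigma+|\kappa\omega+\nabla\sigma|^2=V+\kappa^2|\omega|^2+\sum_{\nu\ge2}\lambda_\nu\kappa^{-\nu}\tag{9}$$
has a formal solution $\sigma=\sum_{\nu\ge1}\sigma_\nu\kappa^{-\nu}$ with smooth periodic $\sigma_\nu$ and constant $\lambda_\nu$. It is found by inverting $\omega\cdot\nabla$ at each order. In particular, $\sigma_1=\sum_k w_k/(2\omega\cdot\alpha_k)$.

**Lemma 2.** *The coefficients of $F$ and the gradients $\nabla\sigma_\nu$ extend meromorphically to $\mathbb C^2$, with poles only on pole lines.*

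*Proof.* For $\hbar=1$ put $\psi=e^{\kappa\omega\cdot x+\sigma}$ and $\Phi=F\psi/\psi$. For $\hbar=0$ put $\Phi=F(x,-i(\kappa\omega+\nabla\sigma))$. Since $F$ is an integral,
$$\hbar\Delta\Phi+2(\kappa\omega+\nabla\sigma)\cdot\nabla\Phi=0.$$
By induction on the powers of $\kappa$, the coefficients of $\Phi$ are constant.

We now use induction on $\nu$, for all $\omega$ at once. Put $k=N-1-\nu$, and assume the lemma for $\nabla\sigma_\mu$ with $\mu<\nu$ and for $F_l$ with $l>k$. Equation (9) gives $\omega\cdot\nabla\sigma_\nu$. The coefficient of $\kappa^k$ in $\Phi$ gives $\nabla P(\omega)\cdot\nabla\sigma_\nu$. Solving these two equations, we get
$$\nabla\sigma_\nu=c\,F_k(x,\omega)\,\omega^\perp+(\text{meromorphic terms}),\qquad c\ne0.\tag{10}$$
So it suffices to treat $F_k$.

By (1), $p\cdot\partial_xF_k$ is meromorphic. As for Killing tensors, all derivatives of order $k+1$ of the coefficients of $F_k$ are linear combinations of derivatives of the coefficients of $p\cdot\partial_xF_k$. Hence $F_k$ continues along every path that avoids the pole lines. Near a generic point of a pole line $s=z$ it has the form $A+B\log(s-z)$. Here $A$ is meromorphic, and $B$ is a polynomial in $(x,p)$ that depends only on the line and satisfies $p\cdot\partial_xB=0$.

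Suppose that a branch of $F_k$ is $\Lambda$-periodic over some cell, and take a pole line over an edge of this cell. Let $t$ run along a horizontal line over an interior point of the edge. Then $A$ and $B$ are periodic in $t$. So $B$ is independent of $t$, and therefore of $s$.

The integral of $\partial_t\sigma_\nu$ over a period in $t$ is independent of $s$, since $\partial_s\sigma_\nu$ is periodic. By (10) it has a logarithmic term unless $B(\omega)=0$. Since $\omega$ is almost arbitrary, $B=0$. Thus $F_k$ continues meromorphically across the edge and is periodic over the next cell.

Starting from the cell of the origin, we reach every wall. So $F_k$ has trivial monodromy around every pole line, and it is meromorphic on $\mathbb C^2$. ∎

Call a pole line $s=z$ a *Lamé line* if $\hbar=1$ and $v_j=m(m+1)(s-z)^{-2}+O(1)$ with an integer $m\geq1$. Call every other pole line a *mirror*.

**Lemma 3.** *If $s=z$ is a mirror, then $P$ is even in $p_s$ and $U$ is even in $s-z$.*

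*Proof.* Shift $s$ so that $z=0$, and let $v_j=gs^{-r}+\cdots$ with $g\ne0$, $r\ge2$. Expand in powers of $s$ near a generic point of the line. Give $s$ weight $-1$, give $p_s$ and $p_t$ weight $r/2$, and give functions of $t$ weight $0$.

Write (1) as $\mathcal LF=0$. The part of $\mathcal L$ that raises the weight most is the bracket $D$ with $h=p_s^2+gs^{-r}$. It raises the weight by $r/2+1$. It is the Poisson bracket, except when $\hbar=1$ and $r=2$, where it is the commutator.

Let $X(s,p_s)\ne0$ be weight-homogeneous, of degree $k$ in $p_s$, with $DX=0$. Its leading coefficient $c$ is independent of $s$, so its weight is $kr/2$. We claim that $k$ is even.

In the Poisson case, $X^2-c^2h^k$ lies in $\ker D$ and has weight $kr$ and degree less than $2k$. So it vanishes, and $k$ is even because $h$ is square-free.

In the commutator case, write $Xs^\mu=b(\mu)s^{\mu-k}$ and $I(\mu)=\mu(\mu-1)-g$. Then $b(\mu)I(\mu-k)=I(\mu)b(\mu-2)$. Suppose that $k$ is odd. Comparing roots modulo $2\mathbb Z$ shows that the roots of $I$ differ by an odd integer. Then $g=m(m+1)$, which is excluded. This proves the claim.

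Consequently, a weight-homogeneous $X(s,t,p_s,p_t)\in\ker D$ has weight $\frac r2\deg X$, and its part of top degree is even in $p_s$. Apply this to the component of $F$ of highest weight. That weight must be $Nr/2$, and $P$ is even in $p_s$.

Now differentiate (1) in $t$. Since $\partial_tV$ is holomorphic, $\mathcal L(\partial_tF)$ has weight at most $(N-1)r/2$. So if the highest weight in $\partial_tF$ is at least $(N-2)r/2$, its component lies in $\ker D$. As $\deg\partial_tF\le N-2$, this weight is then exactly $(N-2)r/2$. It follows that $\partial_tF_{N-2}|_{s=0}$ is even in $p_s$, possibly zero.

Let $\gamma^*$ be the reflection of a direction $\gamma$. Let $v_\gamma$ be the summand of $V$ with direction $\gamma$, or zero if there is none. By (2) and the evenness of $P$,
$$\sum_{\gamma\ne\alpha_j}\partial_t(v_\gamma-v_{\gamma^*})\big|_{s=0}\,(Q_\gamma-Q_{\alpha_j})=0.$$
The functions
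$$Q_\gamma-Q_{\alpha_j}=\frac{(\alpha_j\wedge\gamma)P_\theta}{(\gamma\cdot p)(\alpha_j\cdot p)}$$
are linearly independent. So $v_\gamma-v_{\gamma^*}$ is constant on $s=0$. Each $v_\gamma$ with $\gamma\ne\alpha_j$ is determined by its restriction to this line. Hence $U(-s,t)-U(s,t)$ is constant, and the constant is zero. ∎

For a direction $\gamma$, let $\rho_\gamma\le\infty$ be the distance from the origin to the nearest wall with normal $\gamma$. Put $S_\gamma=\{y:|\gamma\cdot y|<\rho_\gamma\}$.

**Lemma 4.** *Let a mirror have unit normal $e$ and wall $e\cdot y=d>0$.*

(a) *If $\gamma$ is active and oblique to $e$, then $v_\gamma$ is elliptic, with $4id(\gamma\cdot e)$ as a period. The parallelogram $\Pi_\gamma=S_\gamma\cap S_{\gamma^*}$ lies in the strip $|e\cdot y|<d$.*

(b) *The reflection in the mirror preserves $V$.*

(c) *Any two mirrors are parallel or orthogonal.*

*Proof.* (a) The complex conjugate line is also a mirror. The product of the two reflections is the translation by $\pm4ide$. It changes $v_\gamma$ by a constant. This constant is zero, since $v_\gamma$ has mean zero on every horizontal line free of poles. So $v_\gamma$ and $v_{\gamma^*}$ are elliptic, and $\Pi_\gamma$ is bounded.

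The walls with normals $\gamma,\gamma^*$ form a family invariant under the reflections in $e\cdot y=\pm d$, and $\Pi_\gamma$ is a component of its complement. If $\Pi_\gamma$ met one of these two lines, it would meet both. It would then be invariant under both reflections, hence unbounded.

(b) By (a) there is a pole line oblique to the mirror, and its image is also a pole line. So (8) holds on this line both for $V$ and for the reflected potential. The two potentials differ by an odd function of $s-z$. By (8) its derivative vanishes, so it is zero.

(c) By (b), the walls of the mirrors form a locally finite family invariant under its own reflections. The chamber containing the origin therefore has angles at most $\pi/2$, and the reflections in its sides generate the whole group [17, Ch. V, §3]. This chamber is centrally symmetric, so it is a strip or a rectangle. ∎

**Lemma 5.** *There exist two mutually oblique pole lines.*

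*Proof.* Suppose not. We shall find tori in $\mathbb C^2$ on which two exponentials dominate $V$, and pass to a limit.

*Step 1.* We claim that the poles of all $w_j$ lie in one horizontal strip, and that every direction is oblique to an active $\alpha_k$ with $w_k$ entire. This is clear if there are no poles.

Let $w_j$ have a pole. Every other $w_k$ is entire or depends only on $t$, so $Z_\beta$ is entire. Take $W_\beta\ne0$. By (7), the poles of $w_j$ are zeros of $W_\beta$, and these lie in a horizontal strip. They include two distinct conjugate points, so $W_\beta$ has at least three terms. These come from three active directions with entire $w_k$. One of the three is oblique to any given direction.

*Step 2.* For large $\tau$, the tori $\mathrm{Im}\,x=-\tau\alpha_j$ lie over one cell. By (6), $u_k$ has poles only where $w_k$ has. So (7) holds for the Fourier expansions on these tori, and by Lemma 2 so do (1)–(5).

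Let $|f|_{j,\tau}$ be the sum of the moduli of the Fourier terms of $f$ on such a torus. Put
$$\mu(\tau)=\max_j|w_j|_{j,\tau},\qquad \mu_j(\tau)=\sum_{k\ne j}|w_k|_{j,\tau}.$$
The functions $\log\mu_j$ are convex. Every Fourier term either grows at least like $e^{c\tau}$ or does not grow. The terms of the second kind have a bounded sum, together with all derivatives. Hence for large $\tau$ and fixed $0<q'<1$,
$$\mu(q'\tau)\le e^{-c\tau}\mu(\tau),\qquad e^{c\tau}\le\mu_j(\tau)\le C\mu(q\tau).\tag{11}$$
The last inequality uses the reality of the $w_k$.

Equation (7), with a fixed $\beta$ for each $j$, gives $\mu(\tau)\le e^{C\tau}\mu(q\tau)^2$. Iterating, we get $\log\mu(\tau)\le\tau^C$. Comparing $\tau$ with $\tau+1$, we see that frequencies larger than a suitable power of $\tau$ contribute $O(1)$, together with all derivatives. So differentiation costs only powers of $\tau$ below.

*Step 3.* Choose $j$ and a sequence $R\to\infty$ with $|w_j|_{j,R}=\mu(R)$. Write $\varepsilon$ for any quantity that is $O(e^{-cR})$ with some $c>0$.

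The largest term of $\mu_j(R)$ is at least $R^{-C}\mu_j(R)$. It is a growing term, so it belongs to a direction oblique to $\alpha_j$. Let $\beta$ be its frequency in $t$. Then $|W_\beta|_{j,\tau}\ge R^{-C}\mu_j(R)$ for $\tau\ge R$.

Fix $\delta>0$ with $q(1+2\delta)<1$. Each of $W_\beta,G_\beta$ has at most $N$ terms, and the differences of their frequencies are bounded away from zero. So there is $\tau\in[R,R+\delta R]$ at which, in each of them, one term exceeds the others by a factor $e^{cR}$. By convexity and (11),
$$|Z_\beta|_{j,\tau}\le C\mu_j(\tau)^2\le C\mu_j(R)\mu_j(2\tau-R)\le\varepsilon\,\mu_j(R)\mu(R).$$
Now (7) shows that on this torus $w_j$ is a single exponential, up to a relative error $\varepsilon$.

Shift the torus to the real plane. Let $Be^{ib\cdot x}$ be the largest Fourier term of $U$. Then
$$v_j=A(e^{ia\cdot x}+\varepsilon),\qquad U=B\cdot O(R^C),$$
and these estimates hold with any fixed number of derivatives. Moreover,
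$$a\cdot\alpha_j>0,\quad b\cdot\alpha_j>0,\quad |a|,|b|\le R^C,\quad 1/B=\varepsilon,\quad B/A=\varepsilon.$$

For $m=a+b$, the terms with $\hat V_a\hat V_b$ dominate the sum in (5). So $a+b$ lies on a critical line. Thus $a$, $b$ and $a+b$ lie on three different critical lines. After passing to a subsequence, $(a,b)$ is a positive multiple of a fixed pair.

*Step 4.* Write $F_{N-2k}=A^kX_k+A^{k-1}BY_k$, where $X_k$ contains the frequencies on $\mathbb R\alpha_j$ and $Y_k$ the others. The mean values of the $F_{N-2k}$ do not depend on $R$. Exact division by $m\cdot p$ is uniformly bounded for $m\in\Lambda^*\setminus0$. By induction on $k$, (1) shows that all derivatives of $X_k,Y_k$ are bounded by powers of $R$, and that
$$\begin{aligned}2p\cdot\partial_xX_k&=\partial_xe^{ia\cdot x}\cdot\partial_pX_{k-1}+\varepsilon,\\ 2p\cdot\partial_xY_k&=\partial_xe^{ia\cdot x}\cdot\partial_pY_{k-1}+\partial_x(U/B)\cdot\partial_pX_{k-1}+\varepsilon.\end{aligned}$$
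The terms with $\hbar$ contain fewer factors $A$ and are included in $\varepsilon$.

It follows that $X_k=\xi_k(p)e^{ika\cdot x}+\varepsilon$. Let $\eta_k(p)$ be the coefficient of $Y_{k+1}$ at $b+ka$. Dividing the equations by $|a|$, we see by induction that $\xi_k$ and $\eta_k$ converge. Denote the fixed pair again by $(a,b)$. The limits satisfy $\xi_0=P$, $\eta_{-1}=0$ and
$$2k(a\cdot p)\xi_k=\partial_a\xi_{k-1},\qquad 2\bigl((b+ka)\cdot p\bigr)\eta_k=\partial_a\eta_{k-1}+\partial_b\xi_k.$$
They are polynomials, and they vanish for large $k$.

Put $F^0=\sum\xi_ke^{ka\cdot x}$ and $F^1=\sum\eta_ke^{(b+ka)\cdot x}$. Along the real flow of $|p|^2+e^{a\cdot x}$, the recursions say that
$$\dot F^0=0,\qquad \dot F^1=e^{b\cdot x}\partial_bF^0.$$
This flow conserves $p_t$ and $h=p_s^2+e^{a\cdot x}$, and $s\to-\infty$ at both ends of every trajectory. Hence $F^0=P(\sqrt h,p_t)$. Call this function $\Phi(h,p_t)$. Then
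$$\dot F^1=\Phi_h\,(e^{b\cdot x})^{\displaystyle\cdot}+b_t(\Phi_{p_t}-2p_t\Phi_h)e^{b\cdot x}.$$
Here $b_s>0$ and $b_t\ne0$. If $|b_tp_t|<b_s\sqrt h$, then $e^{b\cdot x}$ and $F^1$ decay exponentially at both ends. Integrating over the trajectory gives $\Phi_{p_t}=2p_t\Phi_h$. This means that $P_\theta=0$ on an open set, a contradiction. ∎

*Proof of Theorem 2 for indecomposable $V$ and $n=2$.* Suppose that some integral is not a polynomial in $H$. By Lemma 5 there are pole lines, and for $\hbar=0$ all of them are mirrors. Choose one whose wall $e\cdot y=d$ is nearest to the origin. For an active $\gamma$ oblique to $e$, the point $de$ lies in $\Pi_\gamma$. This contradicts Lemma 4(a). ∎

## 3. Smooth Real Operators in Dimension Two

Here $\hbar=1$ and $n=2$. Lemma 6 constructs the integral for $V_{\phi,\rho}$. Lemma 7 describes the pole lines over an obtuse corner of a cell. Lemma 8 gives two more conditions on a Lamé line. We then prove Theorem 1 by examining the cell of the origin.

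**Lemma 6.** *The operator $-\Delta+V_{\phi,\rho}$ has an integral with principal symbol $P=p_1^4\cos^2\phi+p_2^4\sin^2\phi$.*

*Proof.* Put $\alpha_\pm=(\cos\phi,\pm\sin\phi)$. We have $P_\theta=-4p_1p_2(\alpha_+\cdot p)(\alpha_-\cdot p)$. So the critical lines are the four lines that carry the spectrum.

Define $F_2$ by (2) with $C=c_0p_1^2$. The right side of (3) is a linear form in $p$. We must show that it vanishes for $m=0$, and that it vanishes at $p=m^\perp$ for $m\neq0$. Then (3) defines an analytic periodic $F_0$, and (1) holds. For $m=0$ the terms with $a$ and $-a$ cancel.

Let $m=k\alpha_++l\alpha_-$ be off the critical lines. By (4) we have to check (5). Put $c=\cos2\phi$ and $s_k=1/\sinh k\rho$. The Fourier coefficients of $V_{\phi,\rho}$ at $k\alpha_\pm$, $k(\alpha_++\alpha_-)$ and $k(\alpha_+-\alpha_-)$ are, respectively,
$$-ks_k,\qquad \frac{c}{1+c}\,ks_{2k},\qquad -\frac{c}{1-c}\,ks_{2k}.$$
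The sum in (5) equals $2c/\sin^22\phi$ times
$$\begin{aligned}&s_ks_l-s_{k-l}(s_{2l}-s_{2k})-s_{k+l}(s_{2l}+s_{2k})\\&\qquad=s_ks_l-2s_{2k}s_{2l}\bigl(\cosh(k+l)\rho+\cosh(k-l)\rho\bigr)=0.\end{aligned}$$

Now let $m$ lie on a critical line, with summand $v(s)$. The nonparallel pairs in (3) cancel by (4). What remains at $p=m^\perp$ is proportional to a Fourier coefficient of
$$\tfrac14P_3\,(3v^2-v'')+c_0\,(\partial_{p_s}\partial_{p_t}p_1^2)\,v,$$
where $P_3$ is the coefficient of $p_s^3p_t$ in $P$. For the coordinate axes both terms vanish.

For $\alpha_\pm$ we have $P_3=\mp\sin4\phi$ and $\partial_{p_s}\partial_{p_t}p_1^2=\mp\sin2\phi$. Write $f_\rho=\wp(\cdot+i\rho)-\wp_0$. The equation $\wp''=6\wp^2+\mathrm{const}$ gives $3v^2-v''=-12\wp_0v+\mathrm{const}$. So $c_0=6\wp_0\cos2\phi$ works for both lines. ∎

We return to the hypotheses of Section 2. The function $K(\theta)=\cos\theta/\sin^3\theta$ is odd and decreases on $(0,\pi)$. Suppose that several lines of double poles pass through one point, with normals at angles $\theta_k$ and leading coefficients $g_k$. Then (8) gives
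$$\sum_{k\ne j}g_kK(\theta_j-\theta_k)=0\qquad\text{for each }j.\tag{12}$$

**Lemma 7.** *Suppose that two mutually oblique pole lines pass through $x_0\in\mathbb C^2$, and that the normals of all pole lines through $x_0$ can be chosen in a closed right angle. Then exactly three pole lines pass through $x_0$: a mirror and two Lamé lines symmetric with respect to it. Their normals are at angles $0$ and $\pm\phi$ with $\phi<\pi/4$. If the Lamé lines have coefficient $g$, the mirror has a double pole with coefficient $g_0=-gK(2\phi)/K(\phi)$.*

*Proof.* Measure angles so that the extreme normals are at $\pm\phi$, with $\phi\le\pi/4$. Modulo $\pi$, the gap from $\phi$ to $\pi-\phi$ is strictly larger than every other gap between normals. By Lemma 4(b), the reflection in a mirror through $x_0$ preserves this gap. So such a mirror has angle $0$, and the lines with nonzero angles are Lamé lines.

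Consider (8) on the line with angle $\phi$. If there were no line with angle $0$, all terms of (12) would be nonnegative and one would be positive. So that line is present. Its pole is double, since nothing could cancel a higher one. By (12) its coefficient $g_0$ is negative. Hence it is a mirror, and the configuration is symmetric.

Let $\psi$ be the least positive angle, and suppose that $\psi<\phi$. Equation (12) for the angles $\phi$ and $\psi$ gives
$$|g_0|K(\phi)\ge g_\psi K(\phi-\psi)>g_\psi K(\phi),$$
$$|g_0|K(\psi)=g_\psi K(2\psi)+\sum_{\theta>\psi}g_\theta\bigl(K(\theta+\psi)-K(\theta-\psi)\bigr)<g_\psi K(\psi).$$
These inequalities contradict each other. So there are three lines, and (12) gives $g_0$. Since $g_0\ne0$, we have $\phi<\pi/4$. ∎

**Lemma 8.** *Let $s=0$ be a Lamé line, after a shift of $s$, and let $V=gs^{-2}+\sum_{l\ge0}V_l(t)s^l$. Then $V_1=0$, and $(g-2)V_3$ is constant.*

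*Proof.* By (8), $V_1$ is constant. Take $\omega=(1,\eta)$ in the coordinates $(s,t)$, and work near a generic point of the line. By Lemma 2, $\sigma_\nu$ is the sum of a Laurent series in $s$ and a term $J_\nu\log s$ with constant $J_\nu$. By (9), the Laurent series has a pole of order at most $\nu$. Put $z=\kappa s$ and $J=\sum J_\nu\kappa^{-\nu}$. Then
$$e^{\kappa\omega\cdot x+\sigma}=s^Je^{\kappa\eta t}\Phi,\qquad\Phi=\sum_{k\ge0}\kappa^{-k}\Phi_k(z,t),$$
where each $e^{-z}\Phi_k$ is a formal Laurent series in $z^{-1}$. Put $B=\partial_z^2-gz^{-2}-1$ and $E=2z^{-1}\partial_z-z^{-2}$. Equation (9) becomes
$$\bigl(B+JE+J^2z^{-2}+2\eta\kappa^{-1}\partial_t+\kappa^{-2}\partial_t^2\bigr)\Phi=\Bigl(\sum_{l\geq0}\kappa^{-l-2}V_lz^l+\sum_{\nu\ge2}\kappa^{-\nu-2}\lambda_\nu\Bigr)\Phi.\tag{13}$$

On series of this form, $\ker B$ is spanned by $\chi=e^z(1+O(z^{-1}))$. Put $\tilde\chi(z)=\chi(-z)$, and let $\ell(f)$ be the coefficient of $z^{-1}$ in $\tilde\chi f$. Then $\ell(Bf)=0$. The product $R=\chi\tilde\chi$ satisfies $R'''=4(1+gz^{-2})R'-4gz^{-3}R$, so
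$$R=1-\tfrac12gz^{-2}+\tfrac38g(g-2)z^{-4}+\cdots.$$
Also $\chi'\tilde\chi=R'/2+1$ and $\chi\tilde\chi'=R'/2-1$, and $\chi'\tilde\chi'$ is even. Hence
$$\ell(E\chi)=2,\quad\ell(E(z\chi'))=1,\quad\ell(z^2\chi')=-\ell(z\chi)=\tfrac12g,\quad\ell(z^3\chi)=\tfrac38g(g-2).$$

Let $\mathcal M$ be the span of $\chi,z\chi',z^2\chi,z^3\chi',\dots$, with coefficients depending on $t$. The operator $B$ maps each element of this list after the first to a nonzero multiple of the preceding one plus earlier ones. For example, $B(z\chi')=2\chi$. Thus $B\mathcal M=\mathcal M$ and $\ell(\mathcal M)=0$, and $Bf\in\mathcal M$ implies $f\in\mathcal M$.

We solve (13) order by order, applying $\ell$ at each order. Orders $0,1,2$ give $J_1=J_2=0$ and
$$\Phi_0=\chi,\qquad\Phi_1=a(t)\chi,\qquad\Phi_2=\tfrac12\Theta z\chi'+a_2(t)\chi,\qquad\Theta=V_0-2\eta a'.$$
Here $a$ is the coefficient of $s^0$ in $\sigma_1$.

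Put $X=V_1z-J_3E$. Order $3$ gives $J_3=-gV_1/4$ and $\Phi_3\in Y+\mathcal M$, where $Y$ is independent of $t$ and $BY=X\chi$. Order $4$ gives $J_4=0$ and $\Phi_4\in aY+\mathcal M$. Order $5$ gives
$$2J_5=\Theta\,\ell(Y)+\tfrac12\Theta\,\ell(X(z\chi'))+\tfrac38g(g-2)V_3.$$
We have $\ell(X(z\chi'))=-3J_3$. Since $B(z\tilde\chi')=2\tilde\chi$, the number $2\ell(Y)$ is the coefficient of $z^{-1}$ in $z\tilde\chi'X\chi$, which is also $-3J_3$. Therefore $2V_1\Theta+(g-2)V_3$ is independent of $t$.

The formula for $\sigma_1$ gives
$$\partial_t\Theta=\sum_{k\ne j}\frac{\alpha_j\cdot\alpha_k}{\omega\cdot\alpha_k}\,\partial_tv_k\big|_{s=0}.$$
By indecomposability, this rational function of $\eta$ has a pole for generic $t$. But $V_3$ does not depend on $\eta$. Hence $V_1=0$, and the lemma follows. ∎

*Proof of Theorem 1 for $n=2$.* Sufficiency is Lemma 6. For necessity, let $\Omega=\bigcap_\gamma S_\gamma$ be the cell of the origin. By Lemma 5 it is a bounded centrally symmetric polygon.

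*Step 1: a mirror exists.* Let $\alpha$ be the outer normal to a side of $\Omega$. Let $\Omega_\alpha$ be the intersection of the strips $S_\gamma$ with $\gamma\ne\alpha^\perp$. By Lemma 5 it is also a bounded centrally symmetric polygon. Its two angles on the side with normal $\alpha$ are not right angles, and their sum is at least $\pi$. So one of them is obtuse. Let $A$ be its vertex, and let $\alpha'$ be the outer normal to its other side.

The normal of a wall through $A$ either lies between $\alpha$ and $\alpha'$ or is orthogonal to $\alpha$. Hence Lemma 7 applies at every point over $A$ where a pole line with normal $\alpha$ meets an oblique pole line, and $\alpha$ is an extreme normal there.

Apply it to pole lines with normals $\alpha$ and $\alpha'$. We get a mirror whose normal $e$ bisects $\alpha$ and $\alpha'$. Choose coordinates with $e=(1,0)$ and $\alpha,\alpha'=(\cos\phi,\pm\sin\phi)$, where $\phi<\pi/4$. Put $d=e\cdot A$. Then $\rho_\alpha+\rho_{\alpha'}=2d\cos\phi$. The vertices of $\Pi_\alpha$ other than $\pm A$ satisfy $|e^\perp\cdot y|=d\cot\phi>d$.

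*Step 2: there are at most four directions.* Suppose that $\Omega\ne\Omega_\alpha$. Then $\alpha^\perp$ is normal to a side of $\Omega$, and Step 1 applies to it. By Lemma 4(c), the new mirror has normal $e^\perp$. Let its wall be at distance $d'$ from the origin. Then $\Pi_{\alpha^\perp}$ contains points with $|e\cdot y|>d'$, while $\Pi_\alpha$ contains points with $|e^\perp\cdot y|>d$. Lemma 4(a) gives both $d'<d$ and $d<d'$. So $\Omega=\Omega_\alpha$.

Let $\gamma$ be active and oblique to $e$. The point $A$ lies in the closure of $\Pi_\gamma$ and on the line $e\cdot y=d$. By Lemma 4(a) it is a vertex of $\Pi_\gamma$. So walls with normals $\gamma$ and $\gamma^*$ pass through $A$.

One of these directions, say $\gamma$, is not $\alpha^\perp$. If $\gamma\neq\alpha$, apply Lemma 7 where pole lines with normals $\alpha$ and $\gamma$ meet over $A$. By Lemma 4(c) the middle line has normal $e$, so $\gamma=\alpha'$. Thus the only possible active directions are $\alpha,\alpha',e,e^\perp$.

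*Step 3: the oblique summands.* Let $z$ be any pole of $v_\alpha$ with $\mathrm{Im}\,z=\rho_\alpha$, and let $z'$ be any pole of $v_{\alpha'}$ with $\mathrm{Im}\,z'=\rho_{\alpha'}$. The mirror through the intersection of their lines gives
$$v_\alpha(z+\zeta)=v_{\alpha'}(z'-\zeta).$$
So any two such poles $z$ differ by a period of $v_\alpha$, and $v_\alpha$ has no poles with $\rho_\alpha<\mathrm{Im}\,\zeta<\rho_\alpha+2\rho_{\alpha'}$. By Lemma 4(a), $2i(\rho_\alpha+\rho_{\alpha'})$ is a period. Therefore
$$v_\alpha(\zeta)=g\wp(\zeta-z)+g\wp(\zeta-\bar z)+\mathrm{const},$$
where the lattice of $\wp$ is generated by this period and the least real period of $v_\alpha$.

By (8) and Lemma 8, $\wp'(z-\bar z)=0$. So $2i\rho_\alpha$ is a half-period, and $\rho_\alpha=\rho_{\alpha'}$. After a real translation and a dilation, we have $z=z'=i\rho$ and $v_\alpha=v_{\alpha'}=gf_\rho$.

On the line $\alpha\cdot x=i\rho$, the function $V_3$ has a pole of order five at the intersection with $\alpha'\cdot x=i\rho$. Indeed, by Lemma 7 its coefficient is $\pm4gK(2\phi)(\cot^2\phi-\cot^22\phi)\ne0$. Lemma 8 now gives $g=2$. Then $g_0=(\tan^4\phi-1)/4$.

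*Step 4: the remaining summands.* Since $A\in\overline\Omega$, the function $v_e$ has no poles with $|\mathrm{Im}\,x_1|<d$. By Lemmas 7 and 4(c), its poles with $\mathrm{Im}\,x_1=d$ are exactly those given by $2x_1\cos\phi\in2i\rho+2\pi\mathbb Z$. They are double poles with coefficient $g_0$, and $v_e$ is even about each of them and about their conjugates.

The function $(\tan^2\phi-1)f_{2\rho}(2x_1\cos\phi)$ has the same properties. The difference is entire and doubly periodic, hence constant.

So $V-V_{\phi,\rho}$ depends only on $x_2$. Both potentials satisfy (8) on the line $\alpha\cdot x=i\rho$. Therefore their difference is constant. ∎

## 4. Arbitrary Dimension

In this section $\hbar$ is again $0$ or $1$. Lemma 10 passes from $V$ to the part of $V$ whose spectrum lies in a plane. Lemma 11 spreads rotational symmetry from that plane to the whole space. Lemma 12 treats decomposable potentials.

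For a subspace $E$ spanned by vectors of $\Lambda^*$, put $V_E=\sum_{a\in E}\hat V_ae^{ia\cdot x}$. Let $H_E$ be the Hamiltonian on $E$ with this potential.

**Lemma 10.** *If all periodic integrals of $H_E$ are polynomials in $H_E$, then the principal symbol $P$ of every integral $F$ of $H$ is $O(E)$-invariant.*

*Proof.* Almost every $\omega\in E^\perp$ satisfies $|m\cdot\omega|\ge c|m|^{-n-1}$ for all $m\in\Lambda^*\setminus E$, with some $c>0$. Fix such an $\omega$ and replace $p$ by $p+\kappa\omega$. We work with formal Laurent series in $\kappa^{-1}$ whose coefficients are symbols. *Total degree* means degree in $(\kappa,p)$.

The Hamiltonian is now $\kappa^2|\omega|^2+2\kappa\,\omega\cdot p+|p|^2+V$. We remove its frequencies outside $E$ by successive automorphisms $\exp(\kappa^{-\nu}\mathrm{ad}\,\chi_\nu)$, $\nu\ge1$. The symbol $\chi_\nu$ is obtained by inverting $\omega\cdot\partial_x$ on the unwanted part of the coefficient of $\kappa^{1-\nu}$.

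By induction, the Hamiltonian differs from $|p+\kappa\omega|^2$ by terms of total degree at most $0$, and $\deg\chi_\nu\le\nu-1$. So each operator $\kappa^{-\nu}\mathrm{ad}\,\chi_\nu$ lowers the total degree by at least two. In the limit we get commuting series $\tilde H$ and $\tilde F$. The part of $\tilde F$ of total degree $N$ is $P(p+\kappa\omega)$.

The part of $\tilde F$ with frequencies outside $E$ commutes with $\tilde H$. Its leading coefficient in $\kappa$ is annihilated by $\omega\cdot\partial_x$, so this part is zero. The momenta along $E^\perp$ are now parameters, and we set them to zero. Then
$$H'=\tilde H-\kappa^2|\omega|^2=H_E+O(\kappa^{-1}).$$

The leading term of $\tilde F$ in $\kappa$ commutes with $H_E$. So it equals $\kappa^kq_k(H_E)$, where $q_k$ is a polynomial with $k+2\deg q_k\le N$. Subtract $\kappa^kq_k(H')$ and repeat. We obtain $\tilde F=\sum_k\kappa^kq_k(H')$. Taking total degree $N$ shows that $P(p+\kappa\omega)$ depends on $p\in E$ only through $|p|$. The admissible $\omega$ are dense in $E^\perp$, so $P$ is $O(E)$-invariant. ∎

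**Lemma 11.** *Let $V$ be indecomposable. If the principal symbol $P$ of an integral is $O(E)$-invariant for some $E$ with $\dim E\geq2$, then it is $O(n)$-invariant.*

*Proof.* Take $E$ maximal, and suppose that $E\ne\mathbb R^n$. By indecomposability, some $a\in S(V)$ has nonzero components $a'\in E$ and $a''\in E^\perp$. Write $P=Q(u,p'')$ with $u=|p'|^2$.

By (2), $\partial_aP=0$ on the hyperplane $a'\cdot p'=-a''\cdot p''$. Since $\dim E\ge2$, the variables $(u,p'')$ cover an open set on this hyperplane. Hence
$$\partial_{a''}Q=2(a''\cdot p'')\,\partial_uQ$$
identically. This says that $P$ is $O(E+\mathbb Ra'')$-invariant, contrary to maximality. ∎

*Proof of Theorem 1, and of Theorem 2 for indecomposable $V$, when $n\geq3$.* Let $E$ be a plane spanned by two mutually oblique vectors of $S(V)$. Such planes exist, and $V_E$ is indecomposable. Suppose that for one such plane all integrals of $H_E$ are polynomials in $H_E$. Then Lemmas 10 and 11 give the same conclusion for $H$. By Section 2, this completes the classical case.

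In the quantum case it remains to exclude the possibility that every such $V_E$ is equivalent to some $V_{\phi,\rho}$. Call a line $e$ spanned by a vector of $S(V)$ *negative* if the one-dimensional potential $V_e$ has double poles with negative coefficient.

The potential $V_{\phi,\rho}$ has exactly one negative line, the $x_1$-axis. The two lines of its spectrum oblique to this axis make the angle $\phi<\pi/4$ with it. It follows that distinct negative lines are orthogonal. It also follows that a vector of $S(V)$ not orthogonal to a negative line makes an angle less than $\pi/4$ with it. Hence a vector of $S(V)$ is orthogonal to all negative lines but at most one.

Fix one of our planes $E$, with negative line $e$ and oblique directions $\alpha_\pm$. Since $n\ge3$ and $V$ is indecomposable, some $b\in S(V)\setminus E$ is not orthogonal to $E$. We may assume that $b\cdot\alpha_+\ne0$. The plane $E'$ spanned by $b$ and $\alpha_+$ has a negative line $e'\neq e$. It is spanned by two vectors of $S(V)$ oblique to $e'$, and these must be orthogonal to $e$. So $\alpha_+\perp e$, a contradiction. ∎

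**Lemma 12.** *The integrals of $H$ are generated by the momenta along $E_0$ and the integrals of $H_1,\dots,H_r$.*

*Proof.* Let $F$ be an integral. Consider the part of $F$ whose frequencies lie outside the group generated by $S(V)$. It is an integral with zero mean. Since principal symbols are independent of $x$, this part is zero. So $F$ is a symbol on a product of tori, one for each $E_j$, with the momenta along $E_0$ as parameters.

The bracket $D_j$ with $H_j$ maps integrals to integrals. It lowers the degree, because the two top homogeneous parts of an integral are independent of $x$. So $D_j^kF=0$ for large $k$.

Moreover, $D_j^2F=0$ implies $D_jF=0$. In the classical case, $F$ is then bounded and linear in time along the flow of $H_j$. In the quantum case, $D_j$ multiplies the matrix elements between eigenfunctions of $H_j$ by constant multiples of the differences of eigenvalues.

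Hence $D_jF=0$ for all $j$. So in each group of variables $F$ belongs to the space of integrals of $H_j$ of degree at most $N$. These spaces are finite-dimensional, since principal symbols are constant. Therefore $F$ lies in their tensor product, with coefficients polynomial in the momenta along $E_0$. ∎

*Proof of Theorem 2.* By Lemma 12 and the cases already proved, only a nonconstant potential with $n=1$ remains. An integral that is odd in $p$ vanishes at $p=0$. It therefore vanishes on the open set filled by oscillating trajectories, and so its constant leading coefficient is zero. Thus all integrals have even degree. Subtracting powers of $H$ finishes the proof. ∎

*Proof of Theorem 3.* The first assertion is Lemma 12. If all the $V^{(j)}$ are one-dimensional and finite-gap, then the $H_j$, their integrals of odd order and the derivatives along $E_0$ generate a ring of the required kind.

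Suppose that some $V^{(j)}$ is not of this type. By Theorem 1, either all integrals of $H_j$ are polynomials in $H_j$, or $V^{(j)}$ is equivalent to some $V_{\phi,\rho}$. In the second case the poles with negative coefficient are mirrors, and Lemma 3 applies. In both cases, one reflection of $E_j$ preserves the principal symbols of all integrals of $H_j$. By Lemma 12 it preserves the principal symbols of all integrals of $H$. So these symbols do not separate generic points. ∎
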